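\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title[Universal bounds on the multiplicity]{Universal bounds on the multiplicity of\\ weighted Laplace eigenvalues\\ hold exactly up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that on a closed Riemannian manifold of dimension three or four, the $k$th eigenvalue of $-\Delta u=\lambda\rho u$ has multiplicity at most $Ck$, where $C$ does not depend on the density $\rho$. This extends Cheng's multiplicity bound beyond surfaces. The linear growth in $k$ is optimal on every such manifold. The restriction on the dimension is also optimal: on every closed manifold of dimension at least five, the second eigenvalue can have any multiplicity. The upper bound holds as well for the conformal Laplacian in any conformal class. On $\Sp^3$ and $\Sp^4$ we obtain the explicit bound $n(k-1)+1$, which is sharp for $k=2$.
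\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let
\[
L=-\Delta_g+q,\qquad q\in C^\infty(M;\R).
\]
A \emph{density} is a smooth positive function $\rho$ on $M$. The problem
\begin{equation}\label{eq:problem}
Lu=\lambda\rho u
\end{equation}
has eigenvalues $\lambda_1(\rho)<\lambda_2(\rho)\le\lambda_3(\rho)\le\cdots$, repeated according to multiplicity. We write $m_k(\rho)$ for the multiplicity of $\lambda_k(\rho)$. The number of nonpositive eigenvalues does not depend on $\rho$, and we denote it by $k_0$.

There are two main examples. When $q=0$, \eqref{eq:problem} describes an inhomogeneous membrane, and $k_0=1$. When $q=\frac{n-2}{4(n-1)}R_g$, where $R_g$ is the scalar curvature, the $\lambda_k(\rho)$ are the eigenvalues of the conformal Laplacian of the metric $\rho g$. For $n=2$, both examples give the Laplace spectrum of $\rho g$.

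On surfaces, Cheng \cite{Cheng} proved in 1976 that $m_k$ is bounded in terms of $k$ and the genus. Besson \cite{Besson} and Nadirashvili \cite{Nad} obtained bounds linear in $k$, in particular $m_k\le2k-1$ on $\Sp^2$. The sharp result in genus zero was found recently by Chen, Long and Zhang.

\medskip
\noindent{\bf Theorem A.} \cite{CLZ2} \emph{For Schr\"odinger operators on $\Sp^2$, and for Dirichlet Laplacians on bounded connected plane domains, the largest multiplicity of the $k$th eigenvalue is $3$ if $k=2$ and is $k$ if $k\ge3$.}
\medskip

The proofs of these results use the topology of surfaces. For $n\ge3$, Colin de Verdi\`ere \cite{CdV86,CdV87} showed that every multiplicity occurs when the metric is allowed to vary freely. The same is true for Schr\"odinger operators on a ball and for star-shaped Euclidean domains \cite{CLZ1}. The known positive results in higher dimensions need strong geometric control, such as a lower Ricci bound \cite{HKP} or convexity \cite{CLZ1}. For this reason Cheng's theorem is usually regarded as a purely two-dimensional phenomenon.

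These counterexamples leave open the direct analogue of Cheng's problem: is $m_k(\rho)$ bounded independently of $\rho$? The question also arises in eigenvalue optimization, where multiplicity bounds are a basic tool on surfaces and have had to be replaced by other arguments for $n\ge3$; see Karpukhin and Stern \cite{KS}. To our knowledge, no such bound was known on any manifold of dimension $n\ge3$, even for $k=2$. Our main result answers the question in every dimension.

\begin{theorem}\label{thm:main}
Let $(M,g)$ and $L$ be as above.
\begin{enumerate}
\item If $n=3$ or $n=4$, there is a constant $C=C(M,g,q)$ such that
\begin{equation}\label{eq:main}
k-k_0-1\le\sup_\rho m_k(\rho)\le Ck,\qquad\forall k\ge1.
\end{equation}
\item If $n\ge5$, then for every $k\ge\max\{2,k_0+1\}$ and every $m\ge1$ there is a density $\rho$ such that
\[
\lambda_{k-1}(\rho)<\lambda_k(\rho)=\cdots=\lambda_{k+m-1}(\rho)<\lambda_{k+m}(\rho).
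\]
\end{enumerate}
\end{theorem}

The range of $k$ in (2) cannot be enlarged, because $m_1=1$ and $m_k\le k_0$ for $k\le k_0$. On round spheres the upper bound is explicit.

\begin{theorem}\label{thm:sphere}
Let $n\in\{3,4\}$, and let $L$ be the Laplacian or the conformal Laplacian of the unit sphere $\Sp^n$. Then every density satisfies
\begin{equation}\label{eq:sphere}
m_k(\rho)\le n(k-1)+1,\qquad\forall k\ge1.
\end{equation}
In particular $\max_\rho m_2(\rho)=n+1$, and the maximum is attained by $\rho=1$.
\end{theorem}

For $n=2$, the right-hand side of \eqref{eq:sphere} is Nadirashvili's bound $2k-1$. We also obtain a bound for the ordinary Laplace--Beltrami operator.

\begin{cor}\label{cor:scalar}
Let $n\in\{3,4\}$. There is a constant $C$, depending only on $M$ and the conformal class of $g$, such that for every metric $\widetilde g$ in this class with $R_{\widetilde g}\ge0$, the $k$th eigenvalue of $-\Delta_{\widetilde g}$ has multiplicity at most $Ck$. In the standard conformal class of $\Sp^n$, the multiplicity is at most $n(k-1)+1$.
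\end{cor}

\begin{rem}
Theorem \ref{thm:main}(1) concerns exact multiplicity. If $\rho$ is concentrated on many small congruent balls, then arbitrarily many eigenvalues of the conformal Laplacian of $\Sp^n$ lie in $[\lambda_1,(1+\eps)\lambda_1]$. So the theorem does not follow from upper and lower estimates of eigenvalues. We do not determine the best coefficient of $k$ in \eqref{eq:main}. For large $k$, our results place it between $1$ and $n$ in the setting of Theorem \ref{thm:sphere}, and between $1$ and $4$ on every closed three-manifold.
\end{rem}

\subsection{Ideas of the proofs}
For a Schr\"odinger operator $H=-\Delta_g+V$ with $V\in C^\infty(M;\R)$, we write, as in \cite{CLZ2},
\[
p=\#\{j:\lambda_j(H)<0\},\qquad m=\dim\ker H.
\]
All our upper bounds come from the following theorem. It assumes only a one-sided bound on the potential, so the wells of $V$ may have any depth and any shape.

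\begin{theorem}\label{thm:H}
Let $\kappa>0$ and suppose that $V<\kappa$ on $M$.
\begin{enumerate}
\item If $M=\Sp^n$ is the unit sphere, $n\in\{3,4\}$ and $\kappa=n(n-2)/4$, then $m\le np+1$.
\item If $n=3$, then $m\le4p+C(M,g,\kappa)$.
\item If $n=4$, then $m\le C(M,g,\kappa)(p+1)$.
\end{enumerate}
\end{theorem}

For example, the components of a smooth harmonic map $\Phi:M\to\Sp^N$ lie in the kernel of $-\Delta_g-|d\Phi|^2$. If $n\in\{3,4\}$ and this operator has $p$ negative eigenvalues, then $\Phi$ takes values in a subsphere of dimension at most $C(M,g)(p+1)$.

In Section \ref{sec:dual}, we replace $u\in\ker H$ by its charge $\nu=(-\Delta_g+\kappa)u$ and use the Birman--Schwinger form. The cost of multiplying $\nu$ by a function $\chi$ is given by the kernel
\[
G(x,y)\bigl(\chi(x)-\chi(y)\bigr)^2,
\]
where $G$ is the Green function. This kernel has size $d(x,y)^{4-n}$, which is the source of the critical dimension. Taking coordinate functions for $\chi$ proves parts (1) and (2). The use of coordinate multipliers goes back to Payne, P\'olya and Weinberger \cite{PPW}. Multipliers whose squared differences cancel a Green-type kernel also appear in the proof of the planar hot spots theorem \cite{OpenAI}, and that idea suggested the argument on $\Sp^4$.

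On a general four-manifold, the leading term in this computation vanishes and the remainder has no definite sign. In Section \ref{sec:stable}, we compare $\chi\nu$ with $\chi|\nu|$ instead. In a region where $H\ge0$, this bounds the interaction between the positive and negative charges, and gives an estimate $\|\Delta u\|_{L^1}\le C\|u\|_{L^1}$ on interior balls with $C$ independent of $V$. In Section \ref{sec:upper}, we find $O(p+1)$ points such that $H\ge0$ on all annuli that stay away from them, and we deduce part (3). Related decompositions were used in \cite{GNY,Song}. The final counting step follows the method of Colding and Minicozzi \cite{CM}.

Finally, we prove the sharpness. In Section \ref{sec:matrix}, we realize matrices with off-diagonal entries $-G(x_i,x_j)$ by small wells, as in the theory of point interactions \cite{AGHH}. Multiplicities are preserved by the stability principle of Colin de Verdi\`ere \cite{CdV88}; see also \cite[Lemma 2.1]{CLZ2}. In Section \ref{sec:sharp}, we obtain linear growth from a chain of dipoles whose mutual interactions vanish exactly. For $n\ge5$, we show that a dense chain of wells along a closed curve behaves like a single well. Such chains take the place of the tubes in the graph constructions of \cite{CdV87,CLZ1}, and they need no potential barriers.

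\section{The dual form and a commutator identity}\label{sec:dual}

In Sections \ref{sec:dual}--\ref{sec:upper}, we put
\[
L_0=-\Delta_g+\kappa,\qquad\rho=\kappa-V>0,\qquad H=L_0-\rho.
\]
Positive constants $c,C$ depend only on $(M,g,\kappa)$. The letter $G$ denotes both $L_0^{-1}$ and its positive kernel, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. For $\sigma\in L^2(M)$, set
\[
\Q(\sigma)=\int_M\frac{\sigma^2}{\rho}-\langle\sigma,G\sigma\rangle .
\]
This is the form of the operator $1-\rho G$ on $L^2(\rho^{-1}dv_g)$. Its eigenvectors are the functions $\rho u$ with $L_0u=\lambda\rho u$, and the corresponding eigenvalue is $1-\lambda^{-1}$. Hence its negative spectral subspace $\mathcal N$ has dimension $p$, and its kernel is $\rho\ker H$. We write $\mathcal N^\perp$ for the orthogonal complement in $L^2(\rho^{-1}dv_g)$. Then $\Q\ge0$ on $\mathcal N^\perp$, with equality only on $\rho\ker H$.

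For $\chi,v\in C^\infty(M)$, define
\begin{equation}\label{eq:D}
D_\chi(v)=\frac12\iint G(x,y)\bigl(\chi(x)-\chi(y)\bigr)^2L_0v(x)\,L_0v(y).
\end{equation}

\begin{lemma}\label{lem:comm}
Let $f=L_0(\chi v)-\chi L_0v=-2\nabla\chi\cdot\nabla v-v\Delta_g\chi$. Then
\begin{equation}\label{eq:local}
D_\chi(v)=\int_M|\nabla\chi|^2v^2-\langle f,Gf\rangle .
\end{equation}
In particular, $D_\chi(v)$ depends only on the values of $v$ near $\supp\nabla\chi$. If $u\in\ker H$ and $\nu=L_0u=\rho u$, then $\Q(\chi\nu)=D_\chi(u)$.
\end{lemma}

\begin{proof}
Expanding the square in \eqref{eq:D} gives
\[
D_\chi(v)=\langle\chi v,\chi L_0v\rangle-\langle\chi L_0v,G(\chi L_0v)\rangle .
\]
For $v=u$, this is $\Q(\chi\nu)$. Substituting $\chi L_0v=L_0(\chi v)-f$ turns the right-hand side into $\langle\chi v,f\rangle-\langle f,Gf\rangle$. Integration by parts gives $\langle\chi v,f\rangle=\int|\nabla\chi|^2v^2$.
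\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:H}(1)]
Here $L_0$ is the conformal Laplacian, so $G(x,y)=c_n|x-y|^{2-n}$, where $c_n>0$ and $|x-y|$ is the distance in $\R^{n+1}$. Let $x_0,\ldots,x_n$ be the coordinate functions. Since $x\cdot y=1-\frac12|x-y|^2$,
\begin{equation}\label{eq:sphereid}
\sum_{a=0}^n\Q(x_a\sigma)=\Q(\sigma)+\frac{c_n}2\iint|x-y|^{4-n}\sigma(x)\sigma(y).
\end{equation}
Suppose that $\int\sigma=0$. For $n=4$, the last integral is zero. For $n=3$, it is nonpositive. Indeed, $|x-y|$ is an integral of $(\mathbf 1_P(x)-\mathbf 1_P(y))^2$ over half-spaces $P$ against a positive measure, and each $P$ contributes $-2(\int_P\sigma)^2$.

If $m>np+1$, then $\mathcal N\oplus\rho\ker H$ has dimension greater than $(n+1)p+1$. It therefore contains $\sigma\ne0$ with $\int\sigma=0$ and $x_a\sigma\in\mathcal N^\perp$ for all $a$. By \eqref{eq:sphereid},
\[
0\le\sum_a\Q(x_a\sigma)\le\Q(\sigma)\le0 .
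\]
Thus $u=\sigma/\rho$ and all the functions $x_au$ belong to $\ker H$. But $\sum_ax_aH(x_au)=Hu+nu$, so $u=0$. This is a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:H}(2)]
Every closed three-manifold immerses in $\R^4$ \cite{Hirsch}. By the Nash--Kuiper theorem \cite{Kuiper}, $(M,g)$ then has a $C^1$ isometric immersion in $\R^4$. Approximating it in $C^1$, we obtain smooth functions $\chi_1,\ldots,\chi_4$ with
\[
\tfrac9{10}\,g\le\sum_ad\chi_a\otimes d\chi_a\le\tfrac{11}{10}\,g .
\]
Let $T=\frac12\sum_a[\chi_a,[\chi_a,G]]$. By Lemma \ref{lem:comm}, $\sum_a\Q(\chi_a\nu)=\langle\nu,T\nu\rangle$ for every $\nu\in\rho\ker H$. The operator $T$ is a classical pseudodifferential operator of order $-4$, with principal symbol
\[
-\frac12\sum_{a,i,j}\partial_i\chi_a\,\partial_j\chi_a\,\partial_{\xi_i}\partial_{\xi_j}|\xi|^{-2}
=\sum_a\Bigl(\frac{|d\chi_a|^2}{|\xi|^4}-\frac{4\langle d\chi_a,\xi\rangle^2}{|\xi|^6}\Bigr)
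\le-\frac{3}{10|\xi|^4}.
\]
G\aa rding's inequality gives $\langle\nu,T\nu\rangle\le-c\|\nu\|_{H^{-2}}^2+C\|\nu\|^2_{H^{-3}}$. Hence $T$ is negative definite on the orthogonal complement $Z$ of the first $N$ eigenfunctions of $L_0$, for some $N=N(M,g,\kappa)$.

If $m>4p+N$, there is a nonzero $\nu\in Z\cap\rho\ker H$ with $\chi_a\nu\in\mathcal N^\perp$ for all $a$. Then $0\le\sum_a\Q(\chi_a\nu)<0$, which is impossible.
\end{proof}

\section{Estimates on stable balls and annuli}\label{sec:stable}

In this section and the next, $n=4$. We use the standard estimates
\begin{equation}\label{eq:green}
G(x,y)\ge c\,d(x,y)^{-2},\qquad|\nabla_x^i\nabla_y^jG(x,y)|\le C\,d(x,y)^{-2-i-j}\quad(0\le i,j\le2).
\end{equation}
Let $r_0$ be one tenth of the injectivity radius, and write
\[
A(o,r,R)=\{x:r<d(o,x)<R\},\qquad0\le r<R.
\]
An open set $U$ is \emph{stable} if $\langle\phi,H\phi\rangle\ge0$ for all $\phi\in C_c^\infty(U)$. Let $G_U$ be the Dirichlet Green function of $L_0$ on $U$. Throughout, $u\in\ker H$, $\nu=L_0u$, and $\nu_\pm$ are the positive and negative parts of $\nu$.

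\begin{lemma}\label{lem:sign}
Let $U$ be stable, let $0\le\chi\in C_c^\infty(U)$, and let $c_0>0$. Suppose that $h_1,h_2$ are positive continuous functions on $\supp\chi$ such that, for $x,y\in\supp\chi$,
\begin{equation}\label{eq:hyp}
G(x,y)\ge c_0\max_ih_i(x)h_i(y),\qquad
(G-G_U)(x,y)\le\frac{c_0}4\sum_ih_i(x)h_i(y).
\end{equation}
Put $I=4\langle\chi\nu_+,G(\chi\nu_-)\rangle$, $b_i=\int h_i\chi\nu$ and $J_i=\int h_i\chi|\nu|$. Then
\begin{equation}\label{eq:sign}
c_0J_i^2\le I+c_0b_i^2,\qquad I\le2D_\chi(u)+c_0(b_1^2+b_2^2).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from $J_i^2-b_i^2=4\int h_i\chi\nu_+\int h_i\chi\nu_-$. For the second, let $\sigma=\chi|\nu|$ and $\psi=G_U\sigma$. Stability gives $\int\rho\psi^2\le\langle\sigma,\psi\rangle$. By the Cauchy--Schwarz inequality, $\langle\sigma,G_U\sigma\rangle\le\int\sigma^2/\rho$. On the other hand, $\Q(\sigma)=\Q(\chi\nu)-I=D_\chi(u)-I$. Therefore
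\[
I\le D_\chi(u)+\langle\sigma,(G-G_U)\sigma\rangle
\le D_\chi(u)+\frac{c_0}4(J_1^2+J_2^2)
\le D_\chi(u)+\frac I2+\frac{c_0}4(b_1^2+b_2^2).\qedhere
\]
\end{proof}

We shall apply Lemma \ref{lem:sign} in two situations. Let $\Lambda\ge100$.
\begin{itemize}
\item[(a)] $U=B(o,\Lambda r)$ with $\Lambda r\le r_0$, $\supp\chi\subset B(o,2r)$, and $h_1=h_2=1/r$.
\item[(b)] $U=A(o,r/\Lambda,\Lambda R)$ with $0<r<R\le r_0/\Lambda$, $\supp\chi\subset A(o,r/2,2R)$, and
\[
h_1=rG(\cdot,o),\qquad h_2=RG(\cdot,z),\qquad\text{where }d(o,z)=4R.
\]
\end{itemize}
In (b), $h_1$ is comparable to $r\,d(o,\cdot)^{-2}$ and $h_2$ is comparable to $1/R$ on $\supp\chi$. There we also have $d(x,y)\le4R$ and $d(x,y)\le4d(o,x)d(o,y)/r$. So in both cases the first inequality in \eqref{eq:hyp} holds with $c_0$ independent of $\Lambda$.

The function $(G-G_U)(\cdot,y)$ is annihilated by $L_0$ in $U$ and equals $G(\cdot,y)$ on $\partial U$. For $y\in\supp\chi$, the maximum principle bounds it by $C(\Lambda r)^{-2}$ in case (a), and by
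\[
C(\Lambda R)^{-2}+C(r/\Lambda)^2G(\cdot,o)G(y,o)
\]
in case (b). We now fix $\Lambda=\Lambda(M,g,\kappa)$ so large that the second inequality in \eqref{eq:hyp} holds in both cases.

\begin{proposition}\label{prop:ball}
If $r\le r_0$ and $B(o,r)$ is stable, then
\begin{equation}\label{eq:ball}
\int_{B(o,r/2)}\bigl(|\nu|+r^{-1}|\nabla u|\bigr)\le Cr^{-2}\int_{B(o,r)}|u|.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $B(z,\Lambda s)$ be stable, with $\Lambda s\le r_0$. We claim that for $0<\eps<1$,
\begin{equation}\label{eq:eps}
\int_{B(z,s)}|\nu|\le C\sqrt\eps\int_{B(z,3s)}|\nu|+C_\eps s^{-2}\int_{B(z,4s)}|u|.
\end{equation}
The estimates \eqref{eq:green} are invariant under rescaling the metric, so we may assume $s=1$. Write $B_j=B(z,j)$ and $a=\int_{B_4}|u|$. Choose cutoff functions $\chi\in C_c^\infty(B_2)$ and $\zeta\in C_c^\infty(B_4)$, with values in $[0,1]$ and uniformly bounded derivatives, such that $\chi=1$ on $B_1$ and $\zeta=1$ on $B_3$. Since $|\int\chi\nu|=|\int uL_0\chi|\le Ca$, Lemma \ref{lem:sign} gives
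\begin{equation}\label{eq:step1}
\Bigl(\int_{B_1}|\nu|\Bigr)^2\le C(I+a^2),\qquad I\le2D_\chi(u)+Ca^2.
\end{equation}

By Lemma \ref{lem:comm}, $D_\chi(u)=D_\chi(\zeta u)$. For $0<\tau<1/10$, we split the kernel in \eqref{eq:D} by a smooth cutoff into nonnegative parts $K_1+K_2$, where $K_1$ is supported in $\{d(x,y)<\tau\}$ and $K_2$ in $\{d(x,y)>\tau/2\}$. After integration by parts in both variables, $K_2$ contributes at most $C_\tau a^2$ to $D_\chi(\zeta u)$. The kernel $K_1$ is supported in $B_{5/2}\times B_{5/2}$, and $L_0(\zeta u)=\nu$ on $B_{5/2}$.

Take a smooth partition of unity $\{\varphi_j\}$ on $B_{5/2}$, with $\sum\varphi_j\le1$ everywhere, subordinate to balls $B(y_j,\tau)\subset B_3$ whose centers are $\tau/2$-separated. Put $\omega_j=\sup_{B(y_j,2\tau)}|\nabla\chi|^2$. Because $G\le Cd^{-2}$, we have $K_1\le C\min\{\omega_j,\omega_l\}$ on $B(y_j,\tau)\times B(y_l,\tau)$. For each $j$, only boundedly many $l$ contribute. Hence
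\begin{equation}\label{eq:cells}
D_\chi(u)\le C\sum_j\omega_j\Bigl(\int\varphi_j|\nu|\Bigr)^2+C_\tau a^2 .
\end{equation}
The indices with $\omega_j\le\eps$ contribute at most $C\eps(\int_{B_3}|\nu|)^2$.

Suppose that $\omega_j>\eps$. Since $\chi\ge0$ has bounded Hessian, $|\nabla\chi|^2\le C\chi$. So $\chi\ge c\eps$ on $B(y_j,\tau)$, provided that $\tau/\eps$ is small. Moreover,
\[
\Bigl(\int\varphi_j|\nu|\Bigr)^2=4\int\varphi_j\nu_+\int\varphi_j\nu_-+\Bigl(\int uL_0\varphi_j\Bigr)^2,
\]
and $G\ge c\tau^{-2}$ on $B(y_j,\tau)\times B(y_j,\tau)$. These indices therefore contribute at most $C\tau^2\eps^{-2}I+C_\tau a^2$ to \eqref{eq:cells}. Taking $\tau$ to be a small multiple of $\eps$, we obtain
\[
D_\chi(u)\le C\eps\Bigl(\int_{B_3}|\nu|\Bigr)^2+\frac I4+C_\eps a^2 .
\]
Together with \eqref{eq:step1}, this proves \eqref{eq:eps}.

\textbf{Step 2.} We remove the first term on the right of \eqref{eq:eps} by the absorption argument of \cite{Simon}. Call $B(y,s)$ admissible if $d(o,y)+\Lambda s\le r$. Let $S<\infty$ be the supremum of $s^2\int_{B(y,s)}|\nu|$ over all admissible balls. An admissible ball $B(y,s)$ is covered by at most $C$ balls $B(z,s/6)$ centered in it, and each $B(z,s/2)$ is admissible. By \eqref{eq:eps},
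\[
S\le C\sqrt\eps\,S+C_\eps\int_{B(o,r)}|u|.
\]
For small $\eps$ this gives $S\le C\int_{B(o,r)}|u|$. Covering $B(o,3r/4)$ by admissible balls of radius $r/(4\Lambda)$, we obtain the required bound for $\nu$ on $B(o,3r/4)$. The bound for $\nabla u$ follows from the interior estimate
\[
\int_{B(o,r/2)}|\nabla u|\le C\int_{B(o,3r/4)}\bigl(r|L_0u|+r^{-1}|u|\bigr),
\]
which is a consequence of Green's representation formula and \eqref{eq:green}.
\end{proof}

The next estimate controls $u$ near the ends of a stable annulus, however large the ratio of its radii is.

\begin{proposition}\label{prop:neck}
Let $0<100r\le R\le r_0/\Lambda$, and suppose that $A(o,r/\Lambda,\Lambda R)$ is stable. Put $a(s)=s^{-3}\int_{A(o,s/2,2s)}|u|$. Then
\[
a(s)\le C\min\Bigl\{\frac sr,\frac Rs\Bigr\}\bigl(a(r)+a(R)\bigr),\qquad r\le s\le R.
\]
\end{proposition}

\begin{proof}
Write $a_*=a(r)+a(R)$. Let $\chi$ be a standard cutoff function that equals one on $A(o,r,R)$ and is supported in $A(o,0.9r,1.1R)$. Let $\zeta$ be a standard cutoff function that equals one near $\supp\nabla\chi$ and is supported in the two shells
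\[
A_r=A(o,0.8r,1.2r),\qquad A_R=A(o,0.8R,1.2R).
\]
Put $f=L_0(\chi u)-\chi\nu$. Proposition \ref{prop:ball}, applied to balls of radii $r/4$ and $R/4$ centered in these shells, gives
\begin{equation}\label{eq:shell}
\int_{A_r}\bigl(|f|+|L_0(\zeta u)|\bigr)\le Cra_*,\qquad
\int_{A_R}\bigl(|f|+|L_0(\zeta u)|\bigr)\le CRa_* .
\end{equation}
The kernel in \eqref{eq:D} is at most $Cr^{-2}$ on $A_r\times A_r$, and at most $CR^{-2}$ on the rest of $(A_r\cup A_R)^2$. Hence $D_\chi(u)=D_\chi(\zeta u)\le Ca_*^2$.

Take $h_1,h_2$ as in (b). Both are at most $C/r$ on $A_r$ and at most $C/R$ on $A_R$, so $\int h_i|f|\le Ca_*$. Since $\chi u$ vanishes at $o$ and $z$, we have $\int h_iL_0(\chi u)=0$. Thus $|b_i|=|\int h_if|\le Ca_*$. Lemma \ref{lem:sign} now gives $J_i\le Ca_*$, and therefore
\begin{equation}\label{eq:weighted}
\int h_i|L_0(\chi u)|\le Ca_*,\qquad i=1,2.
\end{equation}
For $y\in\supp\chi$, \eqref{eq:green} implies
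\[
s^{-3}\int_{A(o,s/2,2s)}G(x,y)\,dx\le\frac{Cs}{\max\{s,d(o,y)\}^2}
\le C\min\Bigl\{\frac sr\,h_1(y),\frac Rs\,h_2(y)\Bigr\}.
\]
As $\chi u=GL_0(\chi u)$, this and \eqref{eq:weighted} bound the contribution of $\chi u$ to $a(s)$. The function $(1-\chi)u$ contributes only if $s<2r$ or $s>R/2$, and then it contributes at most $8a_*$.
\end{proof}

\section{The upper bound in dimension four}\label{sec:upper}

\subsection{Selection of a finite set}
There are at most $p$ pairwise disjoint unstable open sets, by the min--max principle. This has the following consequence.

\begin{lemma}\label{lem:points}
There is a set $X_0\subset M$ with $|X_0|\le2p$ such that $A(o,r,R)$ is stable whenever $0\le r<R\le r_0$ and $A(o,r/6,6R)\cap X_0=\emptyset$.
\end{lemma}

\begin{proof}
Start with $X_0=\emptyset$. At step $j$, consider the annuli that violate the conclusion, and stop if there are none. Their outer radii have a positive infimum, since all sufficiently small balls are stable. Choose such an annulus $A_j=A(o_j,r_j,R_j)$ with $R_j$ at most twice this infimum. Add to $X_0$ the point $o_j$ and a point $o_j'$ with $d(o_j,o_j')=R_j$.

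Let $j<l$, so that $R_j\le2R_l$. Suppose that $A_l$ meets $B(o_j,R_j)$. Then $o_j$ and $o_j'$ lie in $B(o_l,5R_l)$. They do not lie in $A(o_l,r_l/6,6R_l)$, so both are within distance $r_l/6$ of $o_l$. Hence $R_j\le r_l/3$ and $B(o_j,R_j)\subset B(o_l,r_l/2)$. The latter ball does not meet $A_l$, a contradiction. Thus the $A_j$ are pairwise disjoint, and there are at most $p$ steps.
\end{proof}

Let $X$ be the union of $X_0$ and a fixed $r_0/4$-dense finite subset of $M$. Then $|X|\le2p+C$. Put $\delta(x)=d(x,X)\le r_0/4$. Since a point has zero capacity, Lemma \ref{lem:points} with $r=0$ shows that
\begin{equation}\label{eq:whitney}
B(x,\delta(x)/6)\text{ is stable for every }x\notin X.
\end{equation}
For $\Theta\ge1$, let $T_\Theta$ be the set of all $x\notin X$ for which there are $o_1,o_2\in X$ with
\[
d(x,o_1)\le\Theta\delta(x),\qquad d(x,o_2)\le\Theta\delta(x),\qquad d(o_1,o_2)\ge\delta(x)/\Theta .
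\]
This set contains a midpoint of a closest pair of points of $X$, so it is not empty. Since $\delta$ is $1$-Lipschitz,
\begin{equation}\label{eq:nbhd}
B\bigl(x,0.7\delta(x)\bigr)\subset T_{6\Theta}\qquad\text{for every }x\in T_\Theta .
\end{equation}

\begin{lemma}\label{lem:volume}
We have $\int_{T_\Theta}\delta^{-4}\le C_\Theta|X|$.
\end{lemma}

\begin{proof}
List $X$ as $x_1,x_2,\ldots$ so that each $x_i$ is a point of $X$ farthest from $\{x_1,\ldots,x_{i-1}\}$. Let $t_i$ be its distance from this set, with $t_1=\infty$. The sequence $t_i$ is nonincreasing.

Let $x\in T_\Theta$ and $\delta=\delta(x)$. Every point of $X$ is within distance $\delta/(4\Theta)$ of $X'=\{x_i:t_i\ge\delta/(4\Theta)\}$. Hence $B(x,2\Theta\delta)$ contains two points $x_j,x_i\in X'$ with $j<i$. It follows that $\delta/(4\Theta)\le t_i\le4\Theta\delta$. Therefore
\[
T_\Theta\subset\bigcup_{i\ge2}\bigl\{x\in B(x_i,8\Theta^2t_i):\delta(x)\ge t_i/(4\Theta)\bigr\}.
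\]
Each set in this union contributes at most $C_\Theta$ to the integral.
\end{proof}

\subsection{Counting the solutions}
Fix $K=60\Lambda$ and $\Theta=K+1$. For $u\in\ker H$ and $x\notin X$, put
\[
e(x)=\delta(x)^{-3}\int_{B(x,\delta(x)/2)}|u|,\qquad\alpha=\sup_{T_\Theta}e<\infty .
\]

\begin{lemma}\label{lem:extend}
We have $\sup_{T_{6\Theta}}e\le C\alpha$.
\end{lemma}

\begin{proof}
Let $x\in T_{6\Theta}\setminus T_\Theta$, let $o\in X$ be a nearest point to $x$, and put $s=\delta(x)$. Since $x\notin T_\Theta$, the annulus $A(o,s/K,Ks)$ does not meet $X$. Define
\[
r'=\max\{d(o,y):y\in X,\ d(o,y)<s\},\qquad R'=\min\{d(o,y):y\in X,\ d(o,y)>s\}.
\]
The density of $X$ gives $R'\le r_0$. Put $r=6\Lambda r'\le s/10$ and $R=R'/(6\Lambda)\ge10s$. By Lemma \ref{lem:points}, $A(o,r/\Lambda,\Lambda R)$ is stable.

Since $x\in T_{6\Theta}$, some $o'\in X$ satisfies $s/(12\Theta)\le d(o,o')\le7\Theta s$. Either $d(o,o')\le r'$ or $d(o,o')\ge R'$. Consequently,
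\begin{equation}\label{eq:nearend}
s\le Cr\qquad\text{or}\qquad R\le Cs .
\end{equation}

Suppose that $r'>0$. On $A(o,r/2,2r)$ and on $A(o,R/2,2R)$, we have $\frac12d(o,\cdot)\le\delta\le d(o,\cdot)$. Both shells lie in $T_\Theta$: take $o_1=o$, and take for $o_2$ a point of $X$ at distance $r'$ or $R'$ from $o$, respectively. Each shell is covered by at most $C$ balls $B(y,\delta(y)/2)$ centered in it. Thus $a(r)+a(R)\le C\alpha$. Proposition \ref{prop:neck} and \eqref{eq:nearend} give $e(x)\le a(s)\le C\alpha$.

If $r'=0$, the second alternative in \eqref{eq:nearend} holds. We apply Proposition \ref{prop:neck} with an arbitrary small $r>0$. Since $u$ is bounded, $a(r)\to0$ as $r\to0$, and again $e(x)\le C\alpha$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:H}(3)]
Let $0<\eps<1/40$. By Vitali's lemma, $T_{6\Theta}$ is covered by balls $B_j=B(y_j,\eps\delta(y_j))$, $y_j\in T_{6\Theta}$, such that the concentric balls of one fifth the radius are disjoint. The $B_j$ have bounded overlap. By \eqref{eq:nbhd} and Lemma \ref{lem:volume} for $T_{36\Theta}$, their number is at most $C\eps^{-4}|X|$.

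Suppose that $u\in\ker H$ satisfies $\int_{B_j}u=0$ for every $j$. Let $x\in T_\Theta$ and $\delta=\delta(x)$. The balls $B_j$ that meet $B(x,\delta/2)$ cover it, have radii at most $2\eps\delta$, and lie in $B(x,0.6\delta)$. We apply the $L^1$ Poincar\'e inequality on these balls, and then Proposition \ref{prop:ball} on balls of radius $\delta/20$, which are stable by \eqref{eq:whitney}. This gives
\[
\int_{B(x,\delta/2)}|u|\le C\eps\delta\int_{B(x,0.6\delta)}|\nabla u|\le C\eps\int_{B(x,0.7\delta)}|u|.
\]
By \eqref{eq:nbhd} and Lemma \ref{lem:extend}, it follows that
\[
\alpha\le C\eps\sup_{T_{6\Theta}}e\le C\eps\alpha .
\]
Fix $\eps$ with $C\eps<1$. Then $\alpha=0$, so $u$ vanishes on an open set. By unique continuation, $u=0$. Hence $m$ is at most the number of the balls $B_j$, which is at most $C(p+1)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main} (upper bound), Theorem \ref{thm:sphere} and Corollary \ref{cor:scalar}]
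Let $\rho$ now be any density. If $\lambda_k(\rho)\le0$, then $m_k(\rho)\le k_0$. Otherwise, the operator $H=L-\lambda_k(\rho)\rho$ has potential $V<q$, and it satisfies $p\le k-1$ and $m=m_k(\rho)$. Theorem \ref{thm:H} gives the upper bound in \eqref{eq:main}, and also \eqref{eq:sphere}.

For the corollary, let $\widetilde g=\rho g$, let $k\ge2$, and let $\lambda>0$ be the $k$th eigenvalue of $-\Delta_{\widetilde g}$. Put $a_n=\frac{n-2}{4(n-1)}$. By conformal covariance, $-\Delta_{\widetilde g}-\lambda$ has the same $p$ and $m$ as
\[
-\Delta_g+a_nR_g-(a_nR_{\widetilde g}+\lambda)\rho .
\]
This potential is smaller than $a_nR_g$, so Theorem \ref{thm:H} applies again.
\end{proof}

\section{From matrices to smooth densities}\label{sec:matrix}

From now on, $n\ge3$ is arbitrary. Fix $m\ge1$, and let $\mathcal B$ be the closed unit ball in the space $\Sym(m)$ of real symmetric $m\times m$ matrices. A \emph{family} is a norm-continuous map $t\mapsto\M(t)$ from $\mathcal B$ to the bounded quadratic forms on a real separable Hilbert space. Schr\"odinger operators are regarded as forms on $H^1$. Two families are \emph{congruent} if they differ by a norm-continuous family of linear isomorphisms.

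Let $\mathbf I$ be the square of the norm of $\ell^2$, and let $\mathbf I_p$ be that of $\R^p$. We say that $\M$ has \emph{type $(p,m)$} if $\M\oplus\mathbf I$ is congruent to
\begin{equation}\label{eq:type}
S(t)\oplus(-\mathbf I_p)\oplus\mathbf I,\qquad\text{where }S(t)\in\Sym(m),\quad\max_{t\in\mathcal B}\|S(t)-t\|<1 .
\end{equation}

\begin{lemma}\label{lem:type}
Let $\M$ have type $(p,m)$.
\begin{enumerate}
\item For some $t\in\mathcal B$, the form $\M(t)$ has negative index $p$ and nullity $m$.
\item There is $\eps>0$ with the following property. If $\mathbf I'$ is the square of the norm of any separable Hilbert space, possibly zero, then every family within uniform distance $\eps$ of $\M\oplus\mathbf I'$ has type $(p,m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Brouwer's theorem, the map $t\mapsto t-S(t)$ has a fixed point in $\mathcal B$. There $S(t)=0$, which proves (1).

For (2), note that $\mathbf I'\oplus\mathbf I$ is isometric to $\mathbf I$. So it suffices to consider a small perturbation of \eqref{eq:type}. Its last two diagonal blocks remain definite. Completing squares removes the off-diagonal blocks and changes each diagonal block only slightly. We then normalize the two definite blocks by taking square roots.
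\end{proof}

Let $L_1(t)=-\Delta_g+q_1(t)$, with $q_1:\mathcal B\to C^\infty(M)$ continuous. We assume either that every $L_1(t)$ is positive definite, or that $L_1$ is invertible and independent of $t$. Let $p_0$ be the number of its negative eigenvalues, and let $G_t$ be its Green function. Uniformly in $t$,
\begin{equation}\label{eq:asym}
G_t(x,y)=(c_n+o(1))\,d(x,y)^{2-n}\qquad\text{as }d(x,y)\to0 ,
\end{equation}
where $\Gamma(x,y)=c_n|x-y|^{2-n}$ is the Green function of $-\Delta$ on $\R^n$.

Let $w(t)\ge0$ be continuous in the uniform norm. On $H^1\oplus L^2$, consider the form $\langle\phi,L_1\phi\rangle-2\langle\sqrt w\phi,f\rangle+\|f\|^2$. Completing the square in $f$ or in $\phi$ gives the congruence
\begin{equation}\label{eq:BS}
(L_1-w)\oplus\mathbf I\ \cong\ L_1\oplus\bigl(1-\sqrt w\,G_t\sqrt w\bigr).
\end{equation}
Thus, if $1-\sqrt wG_t\sqrt w$ has type $(p,m)$, then $L_1-w$ has type $(p_0+p,m)$. If $p_0=0$, the converse holds as well.

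A \emph{point family} for $L_1$ is a family of symmetric $N\times N$ matrices such that
\[
\M(t)_{ij}=-G_t(x_i,x_j)\qquad(i\ne j)
\]
for some fixed distinct points $x_1,\ldots,x_N\in M$. The diagonal entries $d_i(t)$ are arbitrary continuous functions.

\begin{lemma}\label{lem:wells}
If there is a point family of type $(p,m)$, then there are smooth functions $w(t)\ge0$, continuous in $t$ in the uniform norm, such that $L_1-w$ has type $(p_0+p,m)$.
\end{lemma}

\begin{proof}
Fix a smooth function $\beta$ on $\R^n$ that is positive on the open unit ball and zero outside it. In normal coordinates at $x_i$, put $\beta_i(x)=\eps^{-1}\beta(x/\eps)$. By \eqref{eq:asym}, the operator $\beta_iG_t\beta_i$, rescaled to the unit ball, converges in norm to $\beta\Gamma\beta$ as $\eps\to0$. The limit is compact and has a positive kernel. So its largest eigenvalue is simple and has a positive eigenfunction.

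Multiply $\beta_i$ by a positive number, continuous in $t$, so that the largest eigenvalue of $K_i=\beta_iG_t\beta_i$ equals $1$. Let $e_i$ be the unit eigenfunction with $\gamma_i=\int\beta_ie_i>0$. For small $\eps$, uniformly in $t$,
\[
1-K_i\ge c\ \text{ on }e_i^\perp,\qquad
c\eps^{(n-2)/2}\le\gamma_i\le\|\beta_i\|_{L^2}\le C\eps^{(n-2)/2}.
\]
Set $\theta_i=1-\gamma_i^2d_i(t)$ and $w(t)=\sum_i\theta_i\beta_i^2$. Note that $\theta_i\to1$.

On the $i$th ball, write $f=s_ie_i/\gamma_i+f_i$ with $s_i\in\R$ and $f_i\perp e_i$. The $i$th diagonal block of $1-\sqrt wG_t\sqrt w$ is exactly
\[
d_i(t)s_i^2+\langle f_i,(1-\theta_iK_i)f_i\rangle .
\]
The function $\beta_ie_i/\gamma_i$ has integral one and bounded $L^1$ norm, while $\|\beta_if_i\|_{L^1}\le o(1)\|f_i\|$. Since $G_t$ is continuous off the diagonal, the $(i,j)$ block is
\[
-G_t(x_i,x_j)s_is_j+o(1)(|s_i|+\|f_i\|)(|s_j|+\|f_j\|).
\]
The rescaled vectors $e_i$ stay close to a fixed vector, so their orthogonal complements can be identified continuously in $t$. After normalizing the positive blocks, our family becomes $\M\oplus\mathbf I+o(1)$. Lemma \ref{lem:type}(2) and \eqref{eq:BS} complete the proof.
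\end{proof}

\section{The sharpness of the growth rate and of the dimension}\label{sec:sharp}

Fix $\eta>0$ smaller than the least positive eigenvalue of $L$. Then $L-\eta$ is invertible and has exactly $k_0$ negative eigenvalues. Suppose that $w(t)\ge0$ is smooth and that
\begin{equation}\label{eq:goal}
L-\eta-w(t)\ \text{ has type }(k-1,m).
\end{equation}
By Lemma \ref{lem:type}(1), for some $t$ the density $\rho=\eta+w(t)$ has the eigenvalue $1$ with multiplicity $m$, and exactly $k-1$ eigenvalues below it. So it remains to construct such families.

\subsection{Linear growth}

\begin{proposition}\label{prop:linear}
Let $n\ge3$ and $m\ge1$. Then \eqref{eq:goal} can be achieved with $k-1=k_0+m$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Dipoles without interaction.}
We first work on $\Sp^n$. Fix $0<\mu<n(n-2)/4$. The Green function of $-\Delta+\mu$ has the form $G(x,y)=F(x\cdot y)$, where
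\begin{equation}\label{eq:ode}
(1-s^2)F''(s)-nsF'(s)=\mu F(s),\qquad-1<s<1 .
\end{equation}
Choose distinct angles $\theta_1,\ldots,\theta_m\in(0,\pi)$, and put
\begin{align*}
z_i&=(\cos\theta_i,\ \sin\theta_i,\ 0,\ldots,0),\\
v_i&=(-\sin\theta_i,\ \cos\theta_i,\ \sqrt{n-1}\cos\theta_i,\ \sqrt{n-1}\sin\theta_i,\ 0,\ldots,0)\in T_{z_i}\Sp^n .
\end{align*}
Define distributions $P_i$ by $P_i\phi=\sqrt\mu\,\phi(z_i)+d\phi(v_i)$. For $i\ne j$ and $s=z_i\cdot z_j$, we have
\[
v_i\cdot z_j=-z_i\cdot v_j,\qquad(v_i\cdot z_j)^2=1-s^2,\qquad v_i\cdot v_j=ns .
\]
Hence \eqref{eq:ode} gives
\begin{equation}\label{eq:zero}
(P_i\otimes P_j)G=\mu F(s)-(1-s^2)F''(s)+nsF'(s)=0 .
\end{equation}

\textbf{Step 2: Control of the interactions.}
Let $\Phi_i(y)=P_iG(\cdot,y)$. We claim that the products $\Phi_i\Phi_j$, $i<j$, are linearly independent. Suppose that $\sum_{i\ne j}a_{ij}\Phi_i\Phi_j=0$ with $a_{ij}=a_{ji}$. Fix $i$ and put $\Psi=\sum_{j\ne i}a_{ij}\Phi_j$. Then $\Phi_i\Psi$ extends smoothly across $z_i$. In normal coordinates at $z_i$, the leading term of $\Phi_i$ is a nonzero multiple of $(v_i\cdot y)|y|^{-n}$.

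If $\Psi\not\equiv0$, then by analyticity its leading term at $z_i$ is a nonzero homogeneous harmonic polynomial $h$. It follows that $(v_i\cdot y)h(y)|y|^{-n}$ is a polynomial. Squaring, we see that the irreducible polynomial $|y|^2$ divides $h$. This is impossible for a nonzero harmonic polynomial. So $\Psi\equiv0$, and its singularities at the points $z_j$ show that all $a_{ij}$ vanish. This proves the claim.

Consequently there is a linear map $b:\Sym(m)\to C_c^\infty(\Sp^n\setminus\{z_1,\ldots,z_m\})$ such that $\int b(t)\Phi_i\Phi_j=t_{ij}$ for $i\ne j$. Let $G_t$ be the Green function of $L_1(t)=-\Delta+\mu+\eps b(t)$. By \eqref{eq:zero} and the resolvent identity,
\[
S(t)_{ij}:=-(P_i\otimes P_j)G_t=\eps t_{ij}+O(\eps^2)\qquad(i\ne j).
\]
Put $S(t)_{ii}=\eps t_{ii}$. Fix $\eps>0$ so small that $S$ has type $(0,m)$ and $0<\mu+\eps b(t)<n(n-2)/4$.

\textbf{Step 3: Each dipole is replaced by two points.}
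Let $z_i'=\exp_{z_i}(\tau v_i)$, $\gamma_i=G_t(z_i,z_i')$ and $\xi=1-\tau\sqrt\mu$. Define a point family on the $2m$ points $z_i,z_i'$ by giving the pair $(z_i,z_i')$, with variables $(a,a')$, the form
\[
-\gamma_i\xi^{-1}(a+\xi a')^2+\eps t_{ii}\tau^2a'^2 .
\]
Its off-diagonal entry is $-\gamma_i$, as required. In the basis
\[
\tau^{-1}(\delta_{z_i'}-\xi\delta_{z_i}),\qquad\gamma_i^{-1/2}\delta_{z_i},
\]
this block is $\operatorname{diag}(\eps t_{ii},-\xi^{-1})$. As $\tau\to0$, the first basis vector tends to $P_i$ and the second tends to zero. So in these bases the whole family converges uniformly to $S\oplus(-\mathbf I_m)$. For small $\tau$, it has type $(m,m)$. By Lemma \ref{lem:wells} and the choice of $\eps$, there are smooth $w_0(t)\ge0$ such that
\[
-\Delta_{\Sp^n}+\tfrac{n(n-2)}4-w_0(t)
\]
has type $(m,m)$.

\textbf{Step 4: Transfer to $M$.}
Cut off $w_0(t)$ in a small neighborhood of a point. This is a small change in $L^{n/2}$, so by the Sobolev inequality it preserves the type. Stereographic projection from that point gives a family $-\Delta-W(t)$ of type $(m,m)$ on $\dot H^1(\R^n)$, where $W(t)\ge0$ is smooth and supported in a fixed ball. As in \eqref{eq:BS}, $1-\sqrt W\,\Gamma\sqrt W$ has type $(m,m)$.

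In normal coordinates on $M$, put $w(t)=r^{-2}W(t)(\cdot/r)$. By \eqref{eq:asym}, the rescaled operators $\sqrt w(L-\eta)^{-1}\sqrt w$ converge in norm to $\sqrt W\,\Gamma\sqrt W$ as $r\to0$, uniformly in $t$. By Lemma \ref{lem:type}(2) and \eqref{eq:BS}, $L-\eta-w$ has type $(k_0+m,m)$ for small $r$.
\end{proof}

\subsection{Arbitrary multiplicities in dimension at least five}
Let $n\ge5$, and let $G$ now be the Green function of $L-\eta$. By \eqref{eq:asym},
\begin{equation}\label{eq:five}
G(x,y)\ge c\,d(x,y)^{-3}-C .
\end{equation}
The next lemma shows that a finite set of points can be tied together so that it acts as one point.

\begin{lemma}\label{lem:wires}
Let $Y_1,\ldots,Y_N\subset M$ be disjoint finite sets, and let $\mu_i(t)$ be nonnegative measures on $Y_i$, continuous in $t$. Suppose that a family $\M$ of $N\times N$ matrices has type $(p,m)$ and satisfies
\[
\M(t)_{ij}=-\langle\mu_i(t),G\mu_j(t)\rangle\qquad(i\ne j).
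\]
Then there is a point family of type $(p,m)$.
\end{lemma}

\begin{proof}
Choose disjoint smooth embedded closed curves $\gamma_i:\R/\mathbb Z\to M$ such that $\gamma_i$ passes through the points of $Y_i$ at rational parameters. Let $\ell$ be a large multiple of their denominators. Put $z_{ia}=\gamma_i(a/\ell)$ for $a\in\mathbb Z/\ell\mathbb Z$, and
\[
\widehat\mu_i(t)=\mu_i(t)+\frac\tau\ell\sum_a\delta_{z_{ia}} .
\]
Let $\widehat\M$ have the same diagonal entries $d_i(t)$ as $\M$, and off-diagonal entries $-\langle\widehat\mu_i,G\widehat\mu_j\rangle$. Then $\widehat\M=\M+O(\tau)$, uniformly in $t$ and $\ell$. Fix $\tau>0$ so that this error is less than half the number $\eps$ in Lemma \ref{lem:type}(2).

Let $\widehat\mu_{ia}>0$ be the mass of $\widehat\mu_i$ at $z_{ia}$. For functions $f_i$ on $\mathbb Z/\ell\mathbb Z$, define
\[
\mathcal E_i(f_i)=\frac12\sum_{a\ne b}G(z_{ia},z_{ib})\,\widehat\mu_{ia}\widehat\mu_{ib}\bigl(f_i(a)-f_i(b)\bigr)^2 .
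\]
In the variables $f_i(a)\widehat\mu_{ia}$, the form
\begin{equation}\label{eq:wireform}
\sum_i\bigl(\mathcal E_i(f_i)+d_i(t)f_i(0)^2\bigr)-\sum_{i\ne j}\langle f_i\widehat\mu_i,G(f_j\widehat\mu_j)\rangle
\end{equation}
is a point family on the points $z_{ia}$. We claim that, uniformly in $t$ and $f$,
\begin{equation}\label{eq:rigid}
(\osc f)^2\le o(1)\,\mathcal E_i(f)\qquad\text{as }\ell\to\infty,
\end{equation}
where the factor $o(1)$ is positive.

Let $\|\cdot\|$ denote the distance to the nearest integer, and put
\[
\mathcal E(f)=\frac1{\ell^2}\sum_{a\ne b}\frac{(f(a)-f(b))^2}{\|(a-b)/\ell\|^3}.
\]
By \eqref{eq:five}, $\mathcal E_i(f)\ge c\tau^2\mathcal E(f)-C(\osc f)^2$. Write $f(a)=\sum_h\widehat f_he^{2\pi\sqrt{-1}\,ha/\ell}$, where $-\ell/2<h\le\ell/2$. By Parseval's identity,
\[
\mathcal E(f)=\sum_h|\widehat f_h|^2\,\frac1\ell\sum_{j=1}^{\ell-1}\frac{4\sin^2(\pi hj/\ell)}{\|j/\ell\|^3}
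\ge c\sum_{h\ne0}|\widehat f_h|^2h^2\log\frac\ell{|h|}.
\]
Here we kept the terms with $j\le\ell/(2|h|)$, each of which contributes at least $16h^2/j$. The Cauchy--Schwarz inequality gives
\[
(\osc f)^2\le C\,\mathcal E(f)\sum_{0<|h|\le\ell/2}\frac1{h^2\log(\ell/|h|)} .
\]
The last sum tends to zero by dominated convergence. This proves \eqref{eq:rigid}.

Write $f_i=s_i+f_i'$, where $s_i\in\R$ and $f_i'(0)=0$. Since $G$ is bounded between distinct curves, the form \eqref{eq:wireform} equals
\[
s^T\widehat\M(t)s+\sum_i\mathcal E_i(f_i')+O\bigl((|s|+\|f'\|_\infty)\|f'\|_\infty\bigr).
\]
Normalize the positive definite form $\sum_i\mathcal E_i(f_i')$ to $\mathbf I'$. By \eqref{eq:rigid}, the family becomes $\widehat\M\oplus\mathbf I'+o(1)$. Lemma \ref{lem:type}(2) shows that it has type $(p,m)$ for large $\ell$.
\end{proof}

\begin{proposition}\label{prop:five}
Let $n\ge5$, $m\ge1$ and $k\ge\max\{2,k_0+1\}$. Then \eqref{eq:goal} can be achieved.
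\end{proposition}

\begin{proof}
Put $p=k-1-k_0\ge0$ and $N=p+m$.

\textbf{Step 1.} We find probability measures $\mu_1^0,\ldots,\mu_N^0$ with disjoint finite supports, and a family $\M^*$ of $N\times N$ matrices of type $(p,m)$, such that
\begin{equation}\label{eq:excess}
a_{ij}(t):=-\M^*(t)_{ij}-\langle\mu_i^0,G\mu_j^0\rangle>0\qquad(i\ne j,\ t\in\mathcal B).
\end{equation}

If $p\ge1$, take distinct Dirac masses. Split $\R^N$ orthogonally as $\R\mathbf 1\oplus F\oplus E$, where $\mathbf 1=(1,\ldots,1)^T$, $\dim F=p-1$ and $E\cong\R^m$. Let $\M^*(t)$ act as $-T$ on $\R\mathbf 1$, as $-1$ on $F$, and as $t$ on $E$. Then \eqref{eq:excess} holds for large $T$.

If $p=0$, then $k_0\ge1$. So the lowest eigenvalue $\lambda$ of $L-\eta$ is negative. Let $\phi>0$ be its eigenfunction, with $\int\phi=1$. For every probability measure $\mu$,
\[
\int(G\mu)\phi=\lambda^{-1}\int\phi\,d\mu<0 .
\]
Suppose that $\mu_1^0,\ldots,\mu_{j-1}^0$ have been chosen. The mean of the vector $(G\mu_i^0)_{i<j}$ with respect to $\phi\,dv_g$ lies in the convex hull of its values outside the supports of these measures. This yields $\mu_j^0$ with $\langle\mu_i^0,G\mu_j^0\rangle<0$ for all $i<j$. Now \eqref{eq:excess} holds for $\M^*(t)=\eps t$ with small $\eps>0$.

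\textbf{Step 2.} For each pair $\{i,j\}$, choose a point $y_{\{i,j\}}$. We take these points distinct and outside all the supports. Let $y_{ij}\ne y_{ji}$ be two points tending to $y_{\{i,j\}}$, and set
\[
\mu_i(t)=\mu_i^0+\sum_{j\ne i}\Bigl(\frac{a_{ij}(t)}{G(y_{ij},y_{ji})}\Bigr)^{1/2}\delta_{y_{ij}} .
\]
The added masses tend to zero, because $G(y_{ij},y_{ji})\to+\infty$. For $i\ne j$, the function $G$ remains bounded on $\supp\mu_i\times\supp\mu_j$ except at $(y_{ij},y_{ji})$. Hence, uniformly in $t$,
\[
-\langle\mu_i(t),G\mu_j(t)\rangle\longrightarrow-\langle\mu_i^0,G\mu_j^0\rangle-a_{ij}(t)=\M^*(t)_{ij}.
\]
Let $\M$ have these off-diagonal entries and the diagonal of $\M^*$. By Lemma \ref{lem:type}(2), $\M$ has type $(p,m)$ once the points are close enough. Lemmas \ref{lem:wires} and \ref{lem:wells} then give \eqref{eq:goal}.
\end{proof}

\begin{proof}[\bf Proof of the sharpness in Theorem \ref{thm:main}]
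The lower bound in \eqref{eq:main} is trivial for $k\le k_0+1$. For larger $k$, it follows from Proposition \ref{prop:linear} with $m=k-k_0-1$. Part (2) follows from Proposition \ref{prop:five}.
\end{proof}

\end{document}
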